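\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\title{A gradient H\"older exponent for singular $p$-Laplace type operators that is independent of $p$ and of the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{defi}[theo]{Definition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemme}[theo]{Lemma}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\F{\mathcal F_p}
\def\tr{\operatorname{tr}}
\def\osc{\operatorname*{osc}}

\begin{document}
\maketitle

\section{Introduction}

Much of the qualitative theory of singular elliptic operators starts from the continuity of the gradient. In \cite{BD}, Birindelli and Demengel prove a $C^{1,\beta}$ estimate and combine it with Hopf's lemma to obtain the uniqueness of the first eigenfunction. They expect such an estimate also when the second order part of the operator depends on the direction of the gradient. Their test case is $|\nabla u|^\gamma\F[u]$, with $-1<\gamma\le0$, $p\ge2$ and
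$$\F[u]=\Delta u+(p-2)\frac{D^2u\,\nabla u\cdot\nabla u}{|\nabla u|^2}.$$
For $1<p<2$ and $\gamma=p-2$, the same expression is the singular $p$-Laplacian.

Gradient H\"older estimates are now known for every $p>1$. See \cite{U,DB,L,T} for $p$-harmonic functions, \cite{AR} for the operators above, and \cite{JS,AP} for the evolution equation
\begin{equation}\label{eq}
\partial_tu-\F[u]=f .
\end{equation}
These proofs rely on the De Giorgi or Krylov--Safonov theory. The exponent they produce deteriorates when the dimension $N$ grows, and also when $p\to1$. In the latter limit ellipticity is lost: every monotone function of $x_1$ solves the limit equation. It is natural to ask whether the true exponent deteriorates as well.

\bigskip
We prove that it does not. \emph{There is an absolute constant $\alpha_0>0$ such that, for every $N\ge2$ and every $1<p\le2$, the solutions of (\ref{eq}) with $f$ bounded and continuous have a gradient which is H\"older continuous with every exponent $\alpha<\alpha_0$.} For $p>2$ the same proof gives an exponent which depends only on an upper bound for $p$. The result applies to $p$-harmonic functions and to the eigenfunctions of $|\nabla u|^\gamma\F[u]$, $-1<\gamma<0$.

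In the plane, the optimal regularity of $p$-harmonic functions was found by Iwaniec and Manfredi \cite{IM}. In higher dimensions there has been much recent progress for $p>2$. Lee and Lee \cite{LL} and Oh \cite{Oh} treat $p$ close to $2$, and Ma, Wang and Zhu \cite{MWZ} treat large $p$. The $C^{p'}$ conjecture is proved in \cite{Cp}, and in \cite{Cp34} for $N=3,4$. For stationary solutions with $p>2$ these results are stronger than ours. Our contribution concerns the singular range $1<p<2$, and the evolution equation for all $p$. In these cases we know of no earlier exponent with the uniformity stated above.

We do not reach the optimal regularity. The planar theory suggests that $p$-harmonic functions are $C^{1,1}$ for all $1<p<2$ and all $N$, whereas our $\alpha_0$ is small and we do not compute it. Moreover only the exponent is uniform: the constant in the estimate depends on $N$ and $p$.

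\bigskip
The proof is a maximum principle for the function
$$\frac{\sqrt{(\partial_eu(x))^+\,(\partial_eu(y))^-}}{\|x-y\|^{\alpha}},$$
in which the direction $e$ is one of the variables, and the gauge $\|\cdot\|$ depends on the two gradients. Varying $e$ controls the second derivatives at $x$ and $y$. The gauge compensates for the weak diffusion along the gradient, and it is chosen so that all but four directions contribute with a favorable sign or through terms that are already controlled. This is what removes $p$ and $N$ from the argument.

Several ingredients are borrowed. Doubling the variables with a concave modulus is the method of Ishii and Lions \cite{IL}, and we use it in the form of the reflection coupling \cite{LR,PP}. The product of two phases is suggested by \cite{ACF}. The reduction to a Liouville theorem follows \cite{Si}. Two-point and three-point maximum principles are also the main tool of \cite{Cp,Cp34}.

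Section 2 contains the definitions and the known results that we need. In Section 3 we state the maximum principle and derive the regularity theorem from it. Section 4 proves the maximum principle, and Section 5 gives the consequences for stationary problems.

\section{Assumptions and known results}

Let $N\ge2$, $p>1$ and $m=p-1$. For $\xi\ne0$ let $\Pi_\xi$ be the orthogonal projection on $\xi^\perp$, and put
$$a(\xi)=\Pi_\xi+m\,\frac{\xi\otimes\xi}{|\xi|^2},\qquad\text{so that}\quad \F[u]=\tr\big(a(\nabla u)D^2u\big).$$
We write $\Omega_r=B_r\times(-r^2,0]$. The seminorm $[\,\cdot\,]_\alpha$ is the H\"older seminorm for the distance $d((x,t),(y,s))=|x-y|+|t-s|^{1/2}$.

\begin{defi}
Let $f$ be continuous. A continuous function $u$ is a subsolution of (\ref{eq}) if, whenever $\varphi$ is smooth and $u-\varphi$ has an interior local maximum, one has at that point
$$\partial_t\varphi\le\tr\big(a(\zeta)D^2\varphi\big)+f .$$
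Here $\zeta=\nabla\varphi$ if $\nabla\varphi\neq0$, and otherwise the inequality is required for at least one unit vector $\zeta$. Supersolutions are defined symmetrically, and a solution is both. An \emph{ancient solution} is a solution in $\R^N\times(-\infty,0]$ with $f=0$.
\end{defi}

The following estimate is due to Jin and Silvestre \cite{JS} for $f=0$, and to Attouchi and Parviainen \cite{AP} in general.

\begin{theo}\label{known}
There exist $\beta\in(0,1)$ and $C$, depending on $N$ and $p$, such that every bounded solution of (\ref{eq}) in $\Omega_1$, with $f$ bounded and continuous, satisfies
$$\sup_{\Omega_{1/2}}|\nabla u|+[\nabla u]_{\beta,\Omega_{1/2}}\le C\big(\|u\|_\infty+\|f\|_\infty\big).$$
\end{theo}

\begin{rema}\label{smooth}
Solutions are stable under locally uniform convergence. If $f=0$, Theorem \ref{known} and Schauder theory show that $u$ is smooth, up to the final time, wherever $\nabla u\ne0$.
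\end{rema}

We shall use the following compactness property twice.

\begin{lemme}\label{comp}
Let $0<\alpha<1$ and $R_j\to\infty$. Let $u_j$ solve (\ref{eq}) in $\Omega_{R_j}$, with right hand sides that tend uniformly to $0$. Suppose that the $\nabla u_j$ are equicontinuous on compact sets, and that for some $b$ and all points $X,Y$,
$$\limsup_j|\nabla u_j(X)-\nabla u_j(Y)|\le b\,d(X,Y)^\alpha,\qquad \liminf_j\ \osc_{\Omega_2}\nabla u_j>0 .$$
Then a subsequence of $u_j-u_j(0)$ converges locally uniformly, together with the gradients, to an ancient solution $u$. Its gradient is not constant and $[\nabla u]_\alpha\le b$.
\end{lemme}

{\em Proof.} Put $\xi_j=\nabla u_j(0)$ and $v_j=u_j-u_j(0)-\xi_j\cdot x$. The $\nabla v_j$ are locally bounded, and $|\partial_tv_j|\le C|D^2v_j|+1$ in the viscosity sense. If $|\nabla v_j|\le M$ on $\overline B_1(x_0)\times[t_0,t_1]$, we compare $v_j$ there with
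$$v_j(x_0,t_0)\pm\Big(2M\sqrt{|x-x_0|^2+r^2}+(C'M/r+2)(t-t_0)\Big),\qquad 0<r\le1 .$$
On the lateral boundary these barriers are steeper than $v_j$, so no extremum of the difference that would violate the comparison lies there. This gives a common modulus of continuity in time. Hence a subsequence of $v_j$ converges with its gradients to some $v$, and $\nabla v$ is not constant.

Suppose that $|\xi_j|\to\infty$ and $\xi_j/|\xi_j|\to\nu$ along a subsequence. Then $\partial_tv=\tr(a(\nu)D^2v)$. The components of $\nabla v$ are ancient solutions of a parabolic equation with constant coefficients and grow sublinearly. They are therefore constant, a contradiction. So we may assume that $\xi_j\to\xi$, and $u=v+\xi\cdot x$. \hfill$\Box$

\section{Regularity}

From now on $\bar p\ge2$ is fixed and $1<p\le\bar p$. Let $\epsilon,\alpha\in(0,1)$ and $\kappa\ge1$ be parameters. For a unit vector $e$, for $z\ne0$ and for $\xi\cdot e>0>\eta\cdot e$, put
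$$\tau=\epsilon\,z\cdot e,\qquad z'=z-(z\cdot e)e,$$
$$\rho^2=|z'|^2+\frac{(z'\cdot\xi)^2}{(\xi\cdot e)^2+m|\xi|^2}+\frac{(z'\cdot\eta)^2}{(\eta\cdot e)^2+m|\eta|^2},$$
$$L(\tau,\rho)=\tfrac14\log(\tau^2+\rho^2)+\tfrac14\log(\tau^2+4\rho^2),$$
$$\ell=\ell_1+\kappa\ell_2,\qquad \ell_1=L(\tau,\rho),\qquad \ell_2=\frac{(\xi\cdot e)^2}{|\xi|^2}+\frac{(\eta\cdot e)^2}{|\eta|^2},$$
and
$$\Phi(\xi,\eta,z,e)=\tfrac12\log(\xi\cdot e)+\tfrac12\log(-\eta\cdot e)-\alpha\,\ell .$$
The function $\ell$ is homogeneous of degree zero in $\xi$ and in $\eta$ separately. Replacing $z$ by $rz$ adds $\log r$ to it, and $\ell\ge\log(\epsilon|z|)$.

\begin{prop}\label{main}
There exist $\epsilon$, $\kappa$ and $\alpha_0\in(0,1)$, depending only on $\bar p$, with the following property. Let $N\ge2$, $1<p\le\bar p$ and $0<\alpha\le\alpha_0$. Let $u_1$ and $u_2$ be smooth solutions of $\partial_tu=\F[u]$ for $t\le0$, near $(x_0,0)$ and $(y_0,0)$ respectively. Suppose that $x_0\ne y_0$ and $\nabla u_1(x_0,0)\cdot e_0>0>\nabla u_2(y_0,0)\cdot e_0$. Then
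$$\Psi(x,y,e,t)=\Phi\big(\nabla u_1(x,t),\nabla u_2(y,t),x-y,e\big),\qquad |e|=1,\quad t\le0,$$
does not have a local maximum at $(x_0,y_0,e_0,0)$.
\end{prop}

We postpone the proof to Section 4 and first deduce our main results.

\begin{theo}\label{liou}
Let $0<\alpha\le\alpha_0$. An ancient solution with $[\nabla u]_\alpha<\infty$ has constant gradient.
\end{theo}

\begin{theo}\label{reg}
Let $N\ge2$, $1<p\le\bar p$ and $0<\alpha<\alpha_0(\bar p)$. Every bounded solution of (\ref{eq}) in $\Omega_1$, with $f$ bounded and continuous, satisfies
$$[\nabla u]_{\alpha,\Omega_{1/2}}\le C(N,p,\alpha)\big(\|u\|_\infty+\|f\|_\infty\big).$$
In particular the absolute constant $\alpha_0(2)$ serves for all $1<p\le2$ and all $N$.
\end{theo}

{\em Proof of Theorem \ref{liou}.} Suppose first that $\nabla u(x,t)\cdot e>0>\nabla u(y,t)\cdot e$ for some $x,y,e,t$. Let $\Lambda>0$ be the supremum of $\exp\Phi(\nabla u(x,t),\nabla u(y,t),x-y,e)$ over all such choices. It is finite, because $2\sqrt{-(\xi\cdot e)(\eta\cdot e)}\le|\xi-\eta|$.

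Both $\Lambda$ and $[\nabla u]_\alpha$ are invariant under translations and under $u\mapsto r^{-1-\alpha}u(rx,r^2t)$. A maximizing sequence therefore gives ancient solutions $u_j$ for which $\exp\Phi\le\Lambda$ everywhere and $\exp\Phi\to\Lambda$ at points $(x_j,0,e_j,0)$ with $|x_j|=1$. The positive numbers $\nabla u_j(x_j,0)\cdot e_j$ and $-\nabla u_j(0,0)\cdot e_j$ have a bounded sum, and their product is bounded away from zero. By Lemma \ref{comp} we obtain an ancient solution for which the supremum is attained. This contradicts Proposition \ref{main} and Remark \ref{smooth}.

Hence, at each time, all nonzero values of $\nabla u$ have the same direction. Where $\nabla u\ne0$ it follows that $\partial_tu=\F[u]=m\Delta u$. We show that this heat equation holds everywhere, by an argument from \cite{BG}. Let $u-\varphi$ have a strict interior local maximum, and let $(x_j,y_j,t_j)$ be a nearby maximum point of
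$$u(x,t)-\varphi(y,t)-j|x-y|^4 .$$
If $x_j\ne y_j$, then $\nabla u(x_j,t_j)\neq0$, and a translate of $\varphi$ touches $u$ from above at $(x_j,t_j)$. Thus $\partial_t\varphi\le m\Delta\varphi$ at $(y_j,t_j)$. If $x_j=y_j$, then $D^2\varphi(y_j,t_j)\ge0$, and the test function $\varphi(y_j,t)+j|x-y_j|^4$ gives $\partial_t\varphi(y_j,t_j)\le0$. So the same inequality holds. Letting $j\to\infty$, and arguing likewise for $-u$, we find that $\partial_tu=m\Delta u$. Since $\nabla u$ grows sublinearly, it is constant. \hfill$\Box$

\bigskip
{\em Proof of Theorem \ref{reg}.} Let $\mathcal U$ be the class of solutions in $\Omega_1$ with $|u|\le1$ and $|f|\le1$, and put
$$\omega(r)=\sup_{u\in\mathcal U}\ \osc_{\Omega_r}\nabla u,\qquad 0<r\le\tfrac12 .$$
Translating and dilating by $1/2$, we get
\begin{equation}\label{recenter}
\osc_{X+\Omega_r}\nabla u\le2\omega(2r)\qquad(u\in\mathcal U,\ X\in\Omega_{1/2},\ r\le\tfrac14).
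\end{equation}
It is therefore enough to show that $\alpha_*=\liminf_{r\to0}\log\omega(r)/\log r$ is at least $\alpha_0$. Theorem \ref{known} gives $\alpha_*>0$. Suppose that $\alpha_*<\alpha_0$.

Let $h(T)=\log\omega(\exp(-T))+\alpha_*T$ for $T\ge1$, so that $\limsup_{T\to\infty}h(T)/T=0$. We select P\'olya peaks of $h$. Given $j$, there is $C_j$ such that $h(T)\le C_j+T/(4j)$, and there are arbitrarily large $S$ with $h(S)\ge-S/(4j)$. Let $T_j$ maximize $h(T)-|T-S|/j$ up to an error $1$. Comparison with $T=S$ shows that $T_j\ge j$ when $S$ is large. Moreover
$$h(T)\le h(T_j)+1+|T-T_j|/j\qquad(T\ge1).$$
With $r_j=\exp(-T_j)$, this implies
\begin{equation}\label{peak}
\omega(\lambda r_j)\le3\,\omega(r_j)\max\big(\lambda^{\alpha_*+1/j},\lambda^{\alpha_*-1/j}\big)\qquad(0<\lambda r_j\le\tfrac13).
\end{equation}
Taking $\lambda r_j=1/3$, we see that $r_j/\omega(r_j)\to0$.

Choose $u_j\in\mathcal U$ with $\osc_{\Omega_{r_j}}\nabla u_j\ge\omega(r_j)/2$. By (\ref{recenter}) and (\ref{peak}), the functions $u_j(r_jx,r_j^2t)/(r_j\omega(r_j))$ satisfy the assumptions of Lemma \ref{comp} with exponent $\alpha_*$. Their limit contradicts Theorem \ref{liou}. \hfill$\Box$

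\section{Maximum principle for pairs of gradients}

We prove Proposition \ref{main} by contradiction, assuming that $\Psi$ has a local maximum. The constants are used as follows:
\begin{itemize}
\item $c_0$ is absolute, and $C_0$ depends only on $\bar p$;
\item $C_1$ depends only on $\bar p$ and $\epsilon$;
\item $c$, $C$ and the constants in $O(\cdot)$ depend only on $\bar p$, $\epsilon$ and $\kappa$.
\end{itemize}
None of them depends on $N$, on $p$ or on the solutions. We fix $\epsilon$ in Section 4.3 and $\kappa$ in Section 4.4. Throughout, $\alpha$ is small in terms of $\bar p$, $\epsilon$ and $\kappa$.

\subsection{The conditions at a maximum point}

Replace $u_i$ by $b_iu_i(rx,r^2t)$ with suitable $b_1,b_2,r>0$. This changes $\Psi$ by a constant, and we may arrange that at the maximum point
$$\xi=\nabla u_1=e+P,\qquad\eta=\nabla u_2=-e+Q,\qquad P,Q\perp e,\qquad\tau^2+\rho^2=1 .$$
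We write $H=D^2u_1$ and $G=D^2u_2$ for the Hessians there. Let $V$ be the span of $e,z,P,Q$, so that $\dim V\le4$, and let $\pi$ be the orthogonal projection on $V$. We extend $\Phi$ and $\ell$ to be homogeneous of degree zero in $e$.

Define $R_P>0$ and positive symmetric matrices $J_P$, $\Gamma_P$, $A_P$ by
$$R_P^2=1+|P|^2,\qquad J_P^2=I-\frac{P\otimes P}{R_P^2},$$
$$\Gamma_P^2=J_P^2+mI,\qquad A_P=(1-m)J_P^2+mI,$$
and similarly for $Q$. These matrices commute and preserve $V$ and $e^\perp$. The quadratic forms $A_P$ and $a(\xi)$ agree on $e^\perp$. By inspection of the eigenvalues,
\begin{equation}\label{norms}
\begin{gathered}
|J_P^{-1}Z|^2=|Z|^2+(Z\cdot P)^2\le(1+mR_P^2)\,|\Gamma_P^{-1}Z|^2,\\
(1+m)|\Gamma_P^{-1}Z|^2=|Z|^2+\frac{(Z\cdot P)^2}{1+mR_P^2},\qquad A_P\le\Gamma_P^2\le(1+m)A_P .
\end{gathered}
\end{equation}
In particular $|\Gamma_P^{-1}z|+|\Gamma_Q^{-1}z|\le C_1$.

Let $\ell'(v,w,Z,E)$ and $\ell''(v,w,Z,E)$ be the first two derivatives at $s=0$ of $\ell$ along
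$$(\xi_s,\eta_s,z_s,e_s)=(\xi+sv,\ \eta+sw,\ z+sZ,\ e+sE).$$

\begin{lemme}\label{bounds}
Put
$$\mathcal N=|J_Pv|+|J_Qw|+|\Gamma_P^{-1}Z|+|\Gamma_Q^{-1}Z|+|J_P^{-1}E|+|J_Q^{-1}E| .$$
Then $|\ell'|\le C\mathcal N$ and $|\ell''|\le C\mathcal N^2$. The same bounds hold for $\ell_1$ with $C_1$ in place of $C$. Moreover
\begin{equation}\label{mono}
\ell''(v,w,0,0)\le\ell''(\pi v,\pi w,0,0).
\end{equation}
\end{lemme}

{\em Proof.} The functions $\ell_1$ and $\ell_2$ depend on $s$ through the quadratic polynomials
$$|e_s|^2,\quad|z_s|^2,\quad z_s\cdot e_s,\quad\xi_s\cdot e_s,\quad\frac{|\xi_s|^2}{R_P^2},\quad\frac{z_s\cdot\xi_s}{\sqrt{1+mR_P^2}},$$
and the three analogous ones for $\eta$. By (\ref{norms}) and $|v|\le R_P|J_Pv|$, their coefficients of order $0$, $1$, $2$ are bounded by $C_1$, $C_1\mathcal N$, $C_1\mathcal N^2$.

With $\lambda=(1+mR_P^2)^{-1}$, the denominator containing $\xi$ in $\rho^2$ equals
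$$(1+mR_P^2)\Big(\lambda\frac{(\xi_s\cdot e_s)^2}{|e_s|^2}+(1-\lambda)\frac{|\xi_s|^2}{R_P^2}\Big),$$
and the last factor is $1$ at $s=0$. Also $L$ is a smooth function of $(\tau,\rho^2)$ near $\tau^2+\rho^2=1$. Thus $\ell_1$ and $\ell_2$ are functions of the nine polynomials whose first two derivatives are bounded by $C_1$. The chain rule gives the estimates.

When $Z=E=0$, the components of $v$ and $w$ in $V^\perp$ only add nonnegative multiples of $s^2$ to $|\xi_s|^2$ and $|\eta_s|^2$. Since $\ell$ is nonincreasing in these two quantities, (\ref{mono}) follows. \hfill$\Box$

\bigskip
The first order condition in $e$ is $\frac12(P-Q)\cdot E=\alpha\,\ell'(0,0,0,E)$ for $E\perp e$. Hence, for every $E$,
$$\big||J_P^{-1}E|-|J_Q^{-1}E|\big|\le|(P-Q)\cdot E|\le C\alpha\big(|J_P^{-1}E|+|J_Q^{-1}E|\big).$$
Write $J=J_P$, $\Gamma=\Gamma_P$ and $R=R_P$. We obtain, in the sense of quadratic forms where appropriate,
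\begin{equation}\label{close}
\begin{gathered}
J_Q^2=(1+O(\alpha))J^2,\qquad\Gamma_Q^2=(1+O(\alpha))\Gamma^2,\\
R_Q=(1+O(\alpha))R,\qquad|J(P-Q)|\le C\alpha .
\end{gathered}
\end{equation}
So the norms attached to $P$ and to $Q$ are interchangeable.

Put $K=\alpha\nabla_z\ell$. The vectors $K$, $\nabla_\xi\ell$ and $\nabla_\eta\ell$ belong to $V$, and Lemma \ref{bounds} gives
\begin{equation}\label{K}
|\Gamma K|\le C_1\alpha,\qquad|J^{-1}\nabla_\xi\ell|+|J^{-1}\nabla_\eta\ell|\le C .
\end{equation}
The first order conditions in $x$ and $y$ are $H\nabla_\xi\Phi=K$ and $G\nabla_\eta\Phi=-K$, that is,
\begin{equation}\label{first}
He=2K+2\alpha H\nabla_\xi\ell,\qquad Ge=2K-2\alpha G\nabla_\eta\ell .
\end{equation}

We turn to the second order conditions. Given $X$, $Y$ and $E\perp e$, we always write
$$v=HX,\qquad w=GY,\qquad Z=X-Y .$$
The second derivative of $\Psi$ in the direction $(X,Y,E)$ is nonpositive. It equals
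$$\mathcal Q(X,Y,E)+D^3u_1[X,X,\nabla_\xi\Phi]+D^3u_2[Y,Y,\nabla_\eta\Phi],$$
where
\begin{align*}
\mathcal Q={}&(v-w)\cdot E-\tfrac12(v\cdot e+P\cdot E)^2-\tfrac12(w\cdot e+Q\cdot E)^2\\
&-|E|^2-\alpha\,\ell''(v,w,Z,E).
\end{align*}
Differentiating the equation in a fixed direction $g$ gives
$$\tr\big(a(\xi)D^2\partial_gu_1\big)-\partial_t\partial_gu_1=2(1-m)\frac{\Pi_\xi Hg\cdot H\xi}{|\xi|^2},$$
and similarly for $u_2$. Also $\partial_t\Psi\ge0$ at the maximum.

Call a centered random vector $(X,Y,E)$ \emph{admissible} if $X$ and $Y$ have covariances $a(\xi)$ and $a(\eta)$, and $E\perp e$ has finite variance. Taking expectations, we get for every admissible vector
\begin{equation}\label{basic}
\begin{gathered}
\mathcal D+\E\,\mathcal Q(X,Y,E)\le0,\\
\mathcal D=2(1-m)\Big(\frac{\Pi_\xi K\cdot H\xi}{|\xi|^2}-\frac{\Pi_\eta K\cdot G\eta}{|\eta|^2}\Big).
\end{gathered}
\end{equation}
All the random vectors below are Gaussian. The rest of the proof consists of three choices in (\ref{basic}).

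\subsection{Smallness of the Hessians}

Let $\|\cdot\|$ be the Hilbert--Schmidt norm, and put
$$\mathcal H^2=\|JH\Gamma\pi\|^2+\|JG\Gamma\pi\|^2 .$$

\begin{lemme}\label{small}
We have $\mathcal H^2\le C\alpha$. Furthermore, every admissible $(X,Y,0)$ of the form (\ref{split}) below satisfies
\begin{equation}\label{zz}
\E\,\ell''(0,0,Z,0)\ge-C\sqrt\alpha .
\end{equation}
\end{lemme}

{\em Proof.} The matrix $\pi\Gamma HJ\pi$ is the transpose of $\pi JH\Gamma\pi$. Moreover $J\le\Gamma$, while $J=I$ and $\Gamma=\sqrt{1+m}\,I$ on $V^\perp$. Therefore
\begin{equation}\label{transp}
\|\Gamma HJ\pi\|+\|\Gamma GJ\pi\|\le C\mathcal H .
\end{equation}
With (\ref{K}) and (\ref{first}) this gives
\begin{equation}\label{He}
|\Gamma He|+|\Gamma Ge|\le C\alpha(1+\mathcal H).
\end{equation}

If $k\perp\xi$, then $k\cdot P=-k\cdot e$, and so $|J^{-1}k|\le\sqrt2\,|k|$. By duality $|\Pi_\xi k|\le\sqrt2\,|Jk|$ for all $k$. The same holds for $\eta$ with $J_Q$. It follows that
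$$a(\xi),\,a(\eta)\le C\Gamma^2,\qquad|\Gamma^{-1}\Pi_\xi K|+|\Gamma^{-1}\Pi_\eta K|\le C\alpha .$$
Since $|J^{-1}\xi|\le|\xi|^2$ and $|J_Q^{-1}\eta|\le|\eta|^2$, inequality (\ref{transp}) yields
\begin{equation}\label{drift}
|\mathcal D|\le C\alpha\mathcal H .
\end{equation}

We consider admissible vectors of the form
\begin{equation}\label{split}
X=X_0+W,\qquad Y=Y_0+W,
\end{equation}
where $X_0,Y_0\in V$, and $W$ is a standard Gaussian vector of $V^\perp$, independent of $(X_0,Y_0,E)$. Then
$$\E\mathcal Q(X,Y,E)=\E\mathcal Q(X_0,Y_0,E)+\E\mathcal Q(W,W,0).$$
By (\ref{transp}) and the symmetry of the Hessians,
$$\E|J\pi HW|^2+\E|J\pi GW|^2\le C\mathcal H^2 .$$
Together with (\ref{mono}) and (\ref{He}), this gives
\begin{equation}\label{perp}
\E\mathcal Q(W,W,0)\ge-C\alpha^2-C\alpha\mathcal H^2 .
\end{equation}
Here the dimension has disappeared. For the rest of this proof let $v=HX_0$ and $w=GY_0$. Since $\dim V\le4$,
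\begin{equation}\label{moments}
\begin{gathered}
\E|\Gamma^{-1}Z|^2\le C,\qquad\E\big(|Jv|^2+|Jw|^2\big)\le C\mathcal H^2,\\
\E\big((v\cdot e)^2+(w\cdot e)^2\big)\le C\alpha^2(1+\mathcal H^2).
\end{gathered}
\end{equation}

Now take $X_0$ and $Y_0$ independent. Let $U$ be the projection of $v-w$ on $e^\perp$, and let $E=\frac16J^2U$. Then $(v-w)\cdot E=\frac16|JU|^2$ and
$$(P\cdot E)^2+(Q\cdot E)^2+|E|^2\le3|J^{-1}E|^2=\tfrac1{12}|JU|^2 .$$
Lemma \ref{bounds} and (\ref{moments}) give
$$\E\mathcal Q(X_0,Y_0,E)\ge\tfrac1{12}\E|JU|^2-C\alpha(1+\mathcal H^2).$$
The projections of $X_0$ and $Y_0$ on $V\cap e^\perp$ have covariances $A_P$ and $A_Q$, which are at least $c\Gamma^2$. The components along $e$ are controlled by (\ref{He}). By independence,
$$\E|JU|^2\ge c\mathcal H^2-C\alpha^2(1+\mathcal H^2).$$
Inserting these bounds, (\ref{drift}) and (\ref{perp}) in (\ref{basic}), we find $c\mathcal H^2\le C\alpha(1+\mathcal H^2)$. So $\mathcal H^2\le C\alpha$.

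Finally take $E=0$ and any joint law of $X_0$ and $Y_0$. By Lemma \ref{bounds}, polarization and (\ref{moments}),
$$\E\,\ell''(v,w,Z,0)=\E\,\ell''(0,0,Z,0)+O(\sqrt\alpha).$$
All the other terms in (\ref{basic}) are at least $-C\alpha^{3/2}$. This proves (\ref{zz}). \hfill$\Box$

\subsection{Two reflections}

There is an absolute constant $c_0>0$ such that
\begin{equation}\label{alt}
\min(L_{\tau\tau},L_{\rho\rho})\le-c_0\qquad\text{on }\ \tau^2+\rho^2=1 .
\end{equation}
Indeed, with $q_j=(\tau^2-j^2\rho^2)/(\tau^2+j^2\rho^2)^2$, we have
$$2L_{\tau\tau}=-q_1-q_2,\qquad2L_{\rho\rho}=q_1+4q_2 .$$
If both were nonnegative, then $q_1\le0\le q_2$. This means $4\rho^2\le\tau^2\le\rho^2$, which is impossible on the circle. Compactness of the circle gives (\ref{alt}).

\medskip
{\bf Claim 1.} If $\epsilon=\epsilon(\bar p)$ is small enough, then $L_{\rho\rho}>-c_0$ at the maximum point.

\medskip
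Suppose that $L_{\rho\rho}\le-c_0$. Then $z'\ne0$, because $L_{\rho\rho}>0$ when $\rho=0$. Put $\hat z=z'/|A_P^{-1/2}z'|$. On $V'=V\cap e^\perp$, the reflection
$$\mathcal R\zeta=\zeta-2(\zeta\cdot A_P^{-1}\hat z)\,\hat z$$
preserves the Gaussian law with covariance $A_P$. By (\ref{close}), the map
$$T=A_P^{1/2}\big(A_P^{-1/2}A_QA_P^{-1/2}\big)^{1/2}A_P^{-1/2}$$
satisfies $A_P^{-1/2}TA_P^{1/2}=I+O(\alpha)$, and it transforms the covariance $A_P$ into $A_Q$.

We couple the projections of $X_0$ and $Y_0$ on $V'$ by $Y_0'=T\mathcal RX_0'$, and draw the components along $e$ from their conditional laws. Then
$$Z=2g\,\hat z+(Z\cdot e)e+Z_1,$$
where $g$ is a standard normal variable, $\E(Z\cdot e)^2\le C_0$ and $\E|\Gamma^{-1}Z_1|^2\le C\alpha^2$.

For fixed $\xi$, $\eta$ and $e$, the function $\rho$ is a Euclidean norm of $z'$. Its value $\lambda$ at $\hat z$ satisfies $1\le\lambda\le C_0$, by (\ref{norms}) and (\ref{close}). Since $\hat z$ is parallel to $z'$,
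$$\E\,\ell''(0,0,Z,0)\le4\lambda^2L_{\rho\rho}+C_0\epsilon+C\alpha\le-4c_0+C_0\epsilon+C\alpha .$$
We fix $\epsilon$ so that $C_0\epsilon\le c_0$. Then (\ref{zz}) is violated, and Claim 1 is proved.

\medskip
By (\ref{alt}) we now have $L_{\tau\tau}\le-c_0$. Let $\tilde e$ be the unit vector in the direction of $\xi/|\xi|-\eta/|\eta|$, and define $\phi\in(0,\pi/2]$ by $\sin\phi=\tilde e\cdot\xi/|\xi|$.

\medskip
{\bf Claim 2.} $|J^{-1}(\tilde e-e)|\le C\alpha$.

\medskip
Let $\mu=|\xi|/|\eta|=1+O(\alpha)$ and $U=P-\mu Q$. Then $\tilde e$ is the direction of $(1+\mu)e+U$. Since $|JQ|\le2$, (\ref{close}) gives $|JU|\le C\alpha$, and therefore $|U\cdot P|\le C\alpha R^2$. The identity $|\xi|^2=\mu^2|\eta|^2$ reads
$$2\,U\cdot P=\mu^2-1+|JU|^2+\frac{(U\cdot P)^2}{R^2}.$$
Thus $2|U\cdot P|\le C\alpha+C\alpha|U\cdot P|$. It follows that $|U\cdot P|+|U|\le C\alpha$, which proves Claim 2.

\medskip
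The reflection in $\tilde e^\perp$ exchanges the directions of $\xi$ and $\eta$, and it is the identity on $V^\perp$. Hence the choice
\begin{equation}\label{mirror}
Y=X-2(X\cdot\tilde e)\tilde e,\qquad E=0
\end{equation}
is admissible and of the form (\ref{split}). For this choice $Z$ is parallel to $\tilde e$, and
$$\E|Z|^2=4\theta^2,\qquad\theta^2=\cos^2\phi+m\sin^2\phi>0 .$$
By Claim 2, $\ell''(0,0,\tilde e,0)\le\epsilon^2L_{\tau\tau}+C\alpha$. So
\begin{equation}\label{gain}
\E\,\ell''(0,0,Z,0)\le-2c_0\epsilon^2\theta^2 .
\end{equation}
Comparing with (\ref{zz}), we obtain
\begin{equation}\label{theta}
\theta^2\le C\sqrt\alpha .
\end{equation}
This is already a contradiction if $p$ stays away from $1$.

\subsection{Nearly opposite gradients}

In the remaining case (\ref{theta}), the gain (\ref{gain}) may be arbitrarily small. We keep the choice (\ref{mirror}) and estimate the errors more precisely. It is here that the term $\kappa\ell_2$ is needed.

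Since $\theta$ is small, $m\le2\theta^2$. By Claim 2,
$$\frac{|P|}{R}\le\cos\phi+|\tilde e-e|\le\theta+C\alpha,$$
and similarly for $Q$. Thus $|P|,|Q|\le2\theta+C\alpha$, and all the norms in Lemma \ref{bounds} are within a factor $2$ of the Euclidean norm. With $v=HX$ and $w=GY$, put
$$\mathcal S^2=\E\big(|v|^2+|w|^2\big),\qquad k_1=|\Pi_\xi K|,\qquad k_2=|\Pi_\eta K| .$$
By (\ref{K}), $|K|\le C_1\alpha$.

We start with $\mathcal D$. By (\ref{first}),
$$H\xi=2K+H(P+2\alpha\nabla_\xi\ell),\qquad G\eta=-2K+G(Q+2\alpha\nabla_\eta\ell).$$
As $\Pi_\xi\le a(\xi)$, we have $|H\Pi_\xi K|\le\mathcal Sk_1$, and likewise $|G\Pi_\eta K|\le\mathcal Sk_2$. Since $m$, $P$ and $Q$ are small,
\begin{equation}\label{e1}
\begin{aligned}
\mathcal D&\ge\tfrac72(k_1^2+k_2^2)-(4\theta+C\alpha)\,\mathcal S\,(k_1+k_2)\\
&\ge3(k_1^2+k_2^2)-C_1\alpha\theta\mathcal S-C\alpha^2\mathcal S^2 .
\end{aligned}
\end{equation}

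Next, (\ref{first}) gives $v\cdot e=2K\cdot X+2\alpha\nabla_\xi\ell\cdot v$, and $\E(K\cdot X)^2\le k_1^2+m|K|^2$. Arguing in the same way for $w$, we get
\begin{equation}\label{e2}
\E\big((v\cdot e)^2+(w\cdot e)^2\big)\le5(k_1^2+k_2^2)+C\alpha^2(\theta^2+\mathcal S^2).
\end{equation}

At $\xi=\pm e$, the Hessian of $(\xi\cdot e)^2/|\xi|^2$ is the form $-2|v|^2+2(v\cdot e)^2$. For small $P$ and $Q$ this implies
\begin{equation}\label{e3}
\ell_2''(v,w,Z,0)\le-|v|^2-|w|^2+2(v\cdot e)^2+2(w\cdot e)^2 .
\end{equation}
Finally, Lemma \ref{bounds} and (\ref{gain}) give
\begin{equation}\label{e4}
\E\,\ell_1''(v,w,Z,0)\le-2c_0\epsilon^2\theta^2+C_1(\theta\mathcal S+\mathcal S^2).
\end{equation}

We insert (\ref{e1})--(\ref{e4}) in (\ref{basic}). For small $\alpha$ we have $5(\frac12+2\alpha\kappa)\le3$, so the total coefficient of $k_1^2+k_2^2$ is nonnegative. What remains is
$$\alpha\Big(2c_0\epsilon^2\theta^2-C_1\theta\mathcal S+(\kappa-C_1)\mathcal S^2\Big)\le C\alpha^2(\theta^2+\mathcal S^2).$$
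Since $C_1$ does not depend on $\kappa$, we can fix $\kappa$ so large that the expression in parentheses on the left is at least $c_0\epsilon^2\theta^2+\mathcal S^2$. As $\theta>0$, the inequality is then false for all $\alpha$ below a number $\alpha_0$ depending only on $\bar p$. This proves Proposition \ref{main}. \hfill$\Box$

\section{Further results for stationary equations}

In this section $N\ge2$, $1<p\le\bar p$ and $0<\alpha<\alpha_0(\bar p)$.

\begin{cor}
Every $p$-harmonic function is locally of class $C^{1,\alpha}$. If $u$ is $p$-harmonic in $\R^N$ and $|u(x)|\le C(1+|x|)^{1+\alpha}$, then $u$ is affine.
\end{cor}

{\em Proof.} By \cite{JLM}, $p$-harmonic functions are viscosity solutions of $\F[u]=0$. They are therefore stationary solutions of (\ref{eq}), and Theorem \ref{reg} applies. For $\alpha<\alpha'<\alpha_0$, scaling gives
$$[\nabla u]_{\alpha',B_{r/2}}\le Cr^{-1-\alpha'}\sup_{B_r}|u| .$$
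Under the growth assumption, the right hand side tends to $0$ as $r\to\infty$. \hfill$\Box$

\bigskip
We end with the singular operators of \cite{BD}. Viscosity solutions are understood as in that paper.

\begin{cor}
Let $-1<\gamma<0$, let $\Omega\subset\R^N$ be open and let $g$ be continuous on $\Omega\times\R$. Every viscosity solution of
$$|\nabla u|^\gamma\F[u]=g(x,u)\qquad\text{in }\Omega$$
belongs to $C^{1,\alpha}_{\rm loc}(\Omega)$. In particular this holds for the eigenfunctions, which correspond to $g=-\lambda|u|^\gamma u$. For $1<p\le2$ the exponent is independent of $N$, $p$ and $\gamma$.
\end{cor}

{\em Proof.} The function $g(x,u(x))$ is continuous. By \cite{AR}, $u$ is of class $C^1$ and is a viscosity solution of
$$\F[u]=g(x,u)\,|\nabla u|^{-\gamma}.$$
The right hand side is continuous and locally bounded, so Theorem \ref{reg} applies. \hfill$\Box$

\end{document}
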